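# Standing eddies are unavoidable in steady Navier–Stokes flow past a row of bluff bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider steady planar Navier–Stokes flow past a periodic row of smooth symmetric obstacles, such as circular cylinders, with the no-slip condition. We prove that at large Reynolds number every symmetric solution contains a pair of recirculating eddies. The theorem concerns the full Navier–Stokes equations. It assumes no boundary-layer ansatz, no pressure distribution, and no bound or convergence as the viscosity tends to zero.

## 1. Introduction

### 1.1 Known results

Prandtl's theory makes two predictions about steady flow at small viscosity. Where the outer flow accelerates, a thin boundary layer stays attached to the wall. Past a bluff body, attached flow is impossible and eddies form.

The first prediction has been justified in several settings: by Gérard-Varet–Maekawa [GM], Guo–Iyer [GI], Gao–Zhang [GZ] and Iyer–Masmoudi [IM1], and for axisymmetric flow by Guo–Li–Ma–Zhang [GLMZ]. Gao and Xin [GX] constructed attached flows in infinitely long convergent nozzles. They stress that a favourable pressure gradient is crucial, and remark that separation is expected when the outer flow decelerates.

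For the second prediction, the strongest results concern the *Prandtl equation with a prescribed adverse pressure*. Separation for that equation was proved by Dalibard–Masmoudi [DM] and Shen–Wang–Zhang [SWZ], and its local structure was analysed further by Duong–Ghoul–Iyer–Maekawa [DGIM]. Reversed Prandtl flows were studied by Iyer–Masmoudi [IM2]. These theorems do not transfer to Navier–Stokes, where the pressure is an unknown and a solution need not have Prandtl's form.

For the full equations, reversed flow is known in special situations, such as Jeffery–Hamel flows and their perturbations in slowly curving channels [Fr]. Corner eddies [Mo] are a viscous effect. For a row of smooth obstacles there are computations [Fo, GA] and a formal asymptotic theory [CC]. To my knowledge, it has not been proved that steady flow past a bluff body must develop eddies at large Reynolds number. We prove this for a row of obstacles.

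### 1.2 The theorem

Let $K_0\subset(-R,R)\times(-1,1)$, with $R$ an integer, be the closure of a $C^\infty$ Jordan domain that contains the origin and is symmetric about the $x$-axis. Let $K=\ell K_0$ with $0<\ell\le1$, and let $\Omega=(\mathbb R\times(-1,1))\setminus K$. We consider

$$
\begin{gathered}
u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0\quad\text{in }\Omega,\\
u=0\ \text{ on }\partial K,\qquad u_2=\partial_yu_1=0\ \text{ on }y=\pm1,\qquad u-e_1\in H^1(\Omega).
\end{gathered}\tag{1}
$$

A solution is *symmetric* if $u_1$ is even and $u_2$ is odd in $y$. By reflection, it is a flow past the row of obstacles $K+(0,2j)$, $j\in\mathbb Z$. Symmetric solutions exist for every $\nu>0$ (see §2.1).

Let $S=\mathbb R\times(0,1)$, and let $D=S\setminus K$ be the upper half of the fluid. Write $u=(\psi_y,-\psi_x)$, with $\psi=0$ on the axis and on $\partial K$. Then $\psi=1$ on $y=1$. The streamlines that enter $D$ from upstream have $0<\psi<1$, so the set $\{\psi<0\}$ consists of trapped fluid.

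**Theorem.** *For every $K_0$ there is $\nu_0>0$ with the following property. If $0<\nu<\nu_0$ and $\nu^{1/1000}\le\ell\le1$, then every symmetric solution of (1) satisfies*

$$\psi<0\quad\text{at some point of }D\text{ with }|x|\le\log^3(1/\nu).$$

*Consequently $D$ contains points of reversed flow ($u_1<0$), an interior stagnation point, and an open set filled by closed streamlines.*

The case $\ell=1$ is a fixed obstacle of arbitrary symmetric shape and blockage ratio. The range of $\ell$ shows that the conclusion persists when the relative spacing of the obstacles grows like a small power of the Reynolds number.

The theorem does not give the size of the eddy or show that it touches the body. It does not cover asymmetric flows or a single body in the whole plane.

### 1.3 Idea of the proof

Suppose there is no eddy. Then $\omega=\Delta\psi$ is nonnegative, so $\psi$ is a nonnegative subharmonic function. This replaces any perturbative hypothesis. There are four steps.

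1. The flow cannot carry information far upstream. We prove a maximum principle that needs no data at the outflow, with only a logarithmic loss in $\nu$ (§3).
2. Vorticity is confined to the streamlines with $\psi$ at most about $\nu^{1/2}$ (§4).
3. There is a long curve, starting at the body, on which $\omega$ is nearly as large as $\nu^{-1/2}$ (§5).
4. This curve must avoid the rear stagnation point, so it covers a pocket of almost stagnant fluid. Vorticity diffuses into the pocket, and this is incompatible with $\psi\ge0$ (§6).

The last step is a rigorous form of the classical observation that a free shear layer must entrain fluid.

Several tools have well-known antecedents. Level curves of vorticity were used systematically by Amick [Am]. The weight in §3 follows the philosophy of Agmon [Ag], and its lower bound uses the length–area method. The slip-velocity bound in Lemma 2 is related to an estimate of Lopes Filho–Nussenzveig Lopes–Xin [LNX]. The last step uses Moser's logarithmic test function for a drift with bounded stream function, as in [SSŠZ].

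## 2. Preliminaries

### 2.1 Existence and the easy consequences

Existence follows from the classical Leray–Hopf argument [Ga]. Let $\eta$ be Hopf's cutoff function of the distance to $K$, and let $b$ be the field with stream function $y(1-\eta)$. It is symmetric, vanishes on $\partial K$, and equals $e_1$ away from $K$. It can be chosen so that
$$\Big|\int(w\cdot\nabla b)\cdot w\Big|\le\frac\nu2\|\nabla w\|_2^2$$
for all solenoidal $w\in H^1$ that vanish on $\partial K$ and are tangent to $y=\pm1$. Such fields have zero flux, so they obey Poincaré's inequality. Galerkin's method in the class of symmetric fields gives a solution $u=b+w$.

By reflection and local regularity, every solution is smooth up to the boundary, and $u-e_1$ tends to zero with all its derivatives as $|x|\to\infty$.

In particular $\{\psi<0\}\cap D$ is bounded. If it is nonempty, $\psi$ has a negative interior minimum, which is a stagnation point. By Sard's theorem $\psi$ takes a negative regular value, and all nearby level sets are unions of closed streamlines. Integrating $\psi_y=u_1$ vertically shows that $u_1<0$ somewhere. So only the first assertion of the theorem needs proof.

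### 2.2 The standing assumption

Put $\Lambda=\log(1/\nu)$. From now on we assume, for contradiction,

$$\psi\ge0\quad\text{in }D\cap\{|x|\le\Lambda^3\}.\tag{H}$$

Constants $c,C>0$ depend only on $K_0$, and $\nu$ is always small in terms of $K_0$. We fix the scales

$$\delta=\nu^{0.495},\qquad a=\nu^{-0.47},\qquad k=a/\delta=\nu^{-0.965},\qquad \rho=\nu^{0.475}.$$

Let $\omega=\Delta\psi$ and $\mathcal L=u\cdot\nabla-\nu\Delta$. Then $\mathcal L\omega=0$ in $D$. Moreover $\omega$ vanishes on the axis, on $y=1$, and at infinity.

On the upper half of $\partial K$ we have $\psi=0$ and $\nabla\psi=0$, so (H) gives $\omega=\partial_n^2\psi\ge0$ there. The function $\omega$ is not identically zero, since otherwise $\psi$ would be harmonic with zero Cauchy data. The maximum principle now gives

$$\omega>0,\qquad \psi\le1,\qquad \mathcal L\psi=-\nu\omega\le0\qquad\text{in }D.\tag{2}$$

We extend $\psi,u,\omega$ by zero into $K$. Then $\psi\in C^{1,1}(\overline S)$ and $\Delta\psi=\omega\ge0$ almost everywhere in $S$. Values of $\omega$ on $\partial K$ always mean limits from the fluid.

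By symmetry, $\partial K$ meets the axis in exactly two points, at right angles. Let $A$ be the right-hand one, the rear stagnation point.

### 2.3 Pointwise bounds

We use the local estimate for the Stokes system with force $f$ and zero data on a smooth boundary portion [Ga, Ch. IV]. For $j=-1,0$, the $W^{j+2,4}$ norm of the velocity $v$ on a smaller ball is at most $C(\|f\|_{W^{j,4}}+\|v\|_{H^1})$.

**Lemma 1.** *In $D$ we have $\omega\le\nu^{-8}$ and $|u|\le C\nu^{-8}$. In $D\cap B(A,\rho)$ we have $\omega\le\nu^{-0.4}$.*

*Proof.* We first show that, for $P\in\partial K$ and $r\le c\ell$,

$$\sup_{B(P,r)}|\omega|\le C\nu r^{-2}m^8,\qquad m:=1+\nu^{-1}\sup_{B(P,4r)}|\psi|.\tag{3}$$

Here $\psi$ is odd in $y$. The function $\tilde\psi(z)=\nu^{-1}\psi(P+rz)$ defines a solution $\tilde u$ with viscosity one in the fluid part of $B_4$, and the rescaled boundary is uniformly smooth.

Since $\tilde\psi\Delta\tilde\psi\ge0$, Caccioppoli's inequality bounds $\tilde u$ in $L^2_{\rm loc}(B_4)$ by $Cm$. Test the vorticity equation with $\xi^4\tilde\psi$, where $\xi$ is a cutoff:
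$$\int\Delta\tilde\psi\,\Delta(\xi^4\tilde\psi)=-\int\tilde\psi\,\Delta\tilde\psi\ \tilde u\cdot\nabla\xi^4 .$$
This gives $\|\xi^2\Delta\tilde\psi\|_2\le Cm^2$, and hence $\|\tilde u\|_{H^1(B_3)}\le Cm^2$.

Thus $\tilde u\otimes\tilde u$ is bounded in $L^4$ by $Cm^4$, and the Stokes estimate bounds $\tilde u$ in $W^{1,4}(B_2)$ by $Cm^4$. Then $\tilde u\cdot\nabla\tilde u$ is bounded in $L^4$ by $Cm^8$. A second application bounds $\tilde u$ in $W^{2,4}\subset C^1$ on the fluid part of $B_1$ by $Cm^8$. This proves (3).

Taking $r=c\ell$ gives $\omega\le C\ell^{-2}\nu^{-7}\le\nu^{-8}$ on $\partial K$, and hence in $D$. Since $\psi-y$ vanishes on $\partial S$ and at infinity and has Laplacian $\omega$, the bound on $u$ follows.

For the last claim, let $h$ be the bounded harmonic function in $B(A,c\ell)\setminus K$ that is zero on $\partial K$ and equals $\operatorname{sgn}y$ on the circular arc. It is odd in $y$ and smooth up to $\partial K$ near $A$. It vanishes on two curves meeting transversally at $A$, so $\nabla h(A)=0$. By comparison and scaling,
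$$0\le\psi\le h\le C\ell^{-2}|z-A|^2$$
in $D$ near $A$. Now (3) with $r=\rho$ and $m\le C\nu^{-0.052}$ gives $\omega\le C\nu^{-0.366}$ on $D\cap B(A,\rho)$. ∎

### 2.4 Uniform energy bounds

Let $S_j=(j,j+1)\times(0,1)$.

**Lemma 2.** *For integers $|j|\le\Lambda^3/2$ and every interval $I\subset[0,1]$,*
$$\int_{S_j}(|u|^2+\omega)\le C,\qquad \int_{S_j\cap\{\psi\in I\}}|u|^2\le C|I|.\tag{4}$$

*Proof.* For $R+1\le J\le\Lambda^3-4$ put
$$N(J)=\max_{|j|\le J}\int_{S_j}(|u|^2+\omega),\qquad T(J)=\max_{|j|\le J}\int_j^{j+1}\psi_y(x,1)^2\,dx .$$

Let $\eta(x)\ge0$ be a cutoff equal to one on $[j,j+1]$ and supported in $(j-1,j+2)$. Test $\Delta\psi=\omega$ with $\eta\psi$ and with $\eta$. Using $0\le\psi\le1$ and $\psi_y(x,0)\ge0$, we get
$$\int\eta|u|^2\le\int_{y=1}\eta\psi_y+\frac12\int\eta''\psi^2,\qquad \int\eta\omega\le\int_{y=1}\eta\psi_y+\int\eta''\psi .$$
Therefore
$$N(J)\le C\big(1+T(J+1)^{1/2}\big).\tag{5}$$

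Next fix a cutoff $\eta_0\in C_c^\infty((-R,R)\times(-1,1))$ equal to one near all the sets $\ell K_0$, $0<\ell\le1$. Fix a smooth nonincreasing $\theta$ with $\theta=1$ on $(-\infty,-1]$, $\theta=0$ on $[2,\infty)$, and $\theta'<0$ on $[0,1]$. Set
$$\zeta=y(1-\eta_0)\,\theta(x-j).$$
Test $\mathcal L\omega=0$ with $\zeta$ on $\{x>-n\}$. Since $\omega=0$ and $\omega_y\le0$ on $y=1$,
$$-\int\omega\,u\cdot\nabla\zeta\le\nu\int\omega\Delta\zeta+o(1)\qquad(n\to\infty).$$

On the left, insert the identities
$$\omega\psi_y=\partial_x(\psi_x\psi_y)+\tfrac12\partial_y(\psi_y^2-\psi_x^2),\qquad -\omega\psi_x=\tfrac12\partial_x(\psi_y^2-\psi_x^2)-\partial_y(\psi_x\psi_y)$$
and integrate by parts. The left side becomes
$$\frac12\int_{y=1}|\theta'(x-j)|\,\psi_y^2+\frac12+O\Big(\int|u|^2|\nabla^2\zeta|\Big)+o(1).$$
The function $\nabla^2\zeta$ is bounded and is supported in a bounded number of cells, near $S_j$ or near the obstacle. Hence $T(J)\le C(1+N(J+1))$.

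Together with (5), this gives $T(J)\le C+\frac12T(J+2)$. By Lemma 1, $T\le C\nu^{-16}$. Iterating about $\Lambda^2$ times gives $T(J)\le C$ for $J\le\Lambda^3/2+1$, and (5) gives the first bound in (4).

For the second, put $g(s)=|I\cap[0,s]|$ and test $\Delta\psi\ge0$ with $\eta g(\psi)$:
$$\int_{\{\psi\in I\}}\eta|u|^2\le|I|\int_{y=1}\eta|\psi_y|+|I|\int|\eta'||u|\le C|I|.\qquad∎$$

## 3. The flow cannot carry information far upstream

Assumption (H) allows streamlines to fold back, so $x$ need not increase along the flow. We construct a substitute for $x$.

Put $v=u+\nu e_1$ and $\lambda=\Lambda^2-1$.

**Lemma 3.** *Let $[x_0,x_0+\lambda]\subset[-\Lambda^3,\Lambda^3]$. Let $\gamma\subset S$ be a simple polygonal arc from $\{x=x_0\}$ to $\{x=x_0+\lambda\}$ that otherwise lies strictly between these lines. If $t$ is its unit tangent, then*
$$\int_\gamma(v\cdot t)_+\ge\nu\Lambda^2/5 .$$

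*Proof.* Let $Q$ be the polygonal Jordan domain bounded by $\gamma$, two vertical segments, and the axis. The function $\Phi=\psi+\nu y$ satisfies $0\le\Phi\le2$ and $\Delta\Phi\ge0$ in $Q$. On the axis, $\Phi=0$ and $\Phi_y\ge\nu$. On $\gamma$, its outer normal derivative is $v\cdot t$.

Map $Q$ conformally onto a rectangle $\{0<s<L,\ 0<h<1\}$, with the axis segment going to $h=0$ and $\gamma$ going to $h=1$. Let $(s(x),0)$ be the image of $(x,0)$. We claim
$$x-x_0\le s(x)+1,\qquad x_0+\lambda-x\le L-s(x)+1.\tag{6}$$

For $x_0<x'<x$, the vertical segment from $(x',0)$ to its first meeting with $\gamma$ has length at most one. Its image joins $h=0$ to $h=1$ and starts at abscissa less than $s(x)$. So the image has length at least one within $\{s\le s(x)+1\}$. By Cauchy–Schwarz and integration in $x'$, this part of the rectangle has area at least $x-x_0$. This proves the first inequality, and the second is symmetric.

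Put $r=\lambda/4$ and
$$\beta(s)=\min\Big\{1,\frac{\sinh s}{\sinh r},\frac{\sinh(L-s)}{\sinh r}\Big\},\qquad P=\beta(s)(1+2h-h^2).$$
Then $0\le P\le2$, $P$ vanishes at $s=0$ and $s=L$, and $\beta''\le\beta$ in the sense of distributions. Integration by parts in the rectangle gives
$$\int\Phi_hP_h=2\int\beta\Phi,\qquad \int\Phi_sP_s\ge-2\int\beta\Phi-\frac8{\sinh r}.$$

The Dirichlet form is conformally invariant. By (6), $P=1$ on a part of the axis of length at least $\lambda/2-2$. Green's formula in $Q$ therefore gives
$$-\frac8{\sinh r}\le\int_Q\nabla\Phi\cdot\nabla P\le2\int_\gamma(v\cdot t)_+-\nu\Big(\frac\lambda2-2\Big).$$
Since $1/\sinh r$ is smaller than any power of $\nu$, the lemma follows. ∎

**Lemma 4 (a cutoff adapted to the flow).** *Let $|X|\le\Lambda^3/4$ and $Z=(X-\Lambda^2,X)\times(0,1)$. There are a Lipschitz function $\chi:\overline S\to[0,1]$ and a function $\mathcal E\ge0$ on $Z$ with the following properties: $\chi=1$ for $x\le X-\Lambda^2+1$, $\chi=0$ for $x\ge X$, $\int_Z\mathcal E\le\nu^{100}$, and*
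$$\mu:=\big(-\chi\,u\cdot\nabla\chi+\nu\chi^2+\mathcal E\big)\mathbf 1_Z\ \ge\ 4\nu|\nabla\chi|^2\quad\text{a.e.}\tag{7}$$

*Proof.* Define
$$\tau(z)=\frac1\nu\inf_\gamma\int_\gamma(v\cdot t)_+,$$
where the infimum is over polygonal paths in $S$ from $\{x\le X-\lambda\}$ to $z$. This function is Lipschitz and vanishes for $x\le X-\lambda$. Erasing loops and passing to a subarc cannot increase the integral. So Lemma 3 gives $\tau\ge\Lambda^2/5$ for $x\ge X$.

At a point of differentiability, appending a short segment to a path shows that $\nabla\tau\cdot e\le(v\cdot e)_+/\nu$ for every unit vector $e$. Hence $\nabla\tau=\sigma v$ with $0\le\sigma\le1/\nu$. It follows that $v\cdot\nabla\tau\ge\nu|\nabla\tau|^2$, and so
$$u\cdot\nabla\tau\ge\nu|\nabla\tau|^2-\nu|\nabla\tau|\ge\frac\nu2\big(|\nabla\tau|^2-1\big).$$

Put $q=e^{-\tau/16}$, $\varepsilon=e^{-\Lambda^2/80}$, $\chi_0=(q-\varepsilon)_+$, and $\chi=\chi_0/(1-\varepsilon)$. Where $q\ge2\varepsilon$ we have $q/2\le\chi_0\le q$, and thus
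$$-\chi_0\,u\cdot\nabla\chi_0\ge\frac\nu{32}\chi_0q\big(|\nabla\tau|^2-1\big)\ge4\nu|\nabla\chi_0|^2-\frac\nu{16}\chi_0^2 .$$
Where $q<2\varepsilon$, the bound $|\nabla\tau|\le|v|/\nu$ gives
$$|\chi\,u\cdot\nabla\chi|+4\nu|\nabla\chi|^2\le C\varepsilon^2\nu^{-1}(1+|u|^2)=:\mathcal E .$$
By Lemma 2, $\int_Z\mathcal E\le\nu^{100}$. ∎

We will use the following energy inequality twice. Let $U\subset D$ be bounded and open. Let $g$ be smooth on $\overline D$ with $\mathcal Lg\le0$ in $U$, and put $f=g_+$. If $\eta$ is Lipschitz and $f\eta=0$ on $\partial U$, testing with $f\eta^2$ gives
$$\nu\int_U|\nabla(f\eta)|^2\le\int_Uf^2\big(\nu|\nabla\eta|^2+\eta\,u\cdot\nabla\eta\big).\tag{8}$$

**Lemma 5 (maximum principle without outflow data).** *Let $|X|\le\Lambda^3/4$, and let $U\subset D\cap\{x<X\}$ be bounded and open. Let $g$ be smooth on $\overline D$, with $\mathcal Lg\le0$ and $g\le\nu^{-8}$ in $U$, and with $g\le0$ on $\partial U\cap\{x<X\}$. Then*
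$$g\le\nu^2\quad\text{in }U\cap\{x\le X-\Lambda^2\}.$$

*Proof.* Let $f=g_+\mathbf 1_U$. By (8) with $\eta=\chi$, and by (7),
$$\int|\nabla(f\chi)|^2\le\int f^2\chi^2+\nu^{83}.$$
Since $f\chi$ vanishes on $\partial S$, we have $\pi^2\int f^2\chi^2\le\int|\nabla(f\chi)|^2$. Hence $\int|\nabla(f\chi)|^2\le2\nu^{83}$.

Suppose $g=m>0$ at a point of $U$ with $x\le X-\Lambda^2$. By the ordinary maximum principle, the component of $U\cap\{g>m/2\}$ containing this point reaches the line $x=X$. So it meets every vertical line with $X-\Lambda^2<x<X-\Lambda^2+1$. On each such line $\chi=1$ and $\int_0^1f_y^2\,dy\ge m^2/4$. Thus $m^2\le8\nu^{83}$. ∎

Apply Lemma 5 with $g=\omega-\nu$, $X=-R$ and $U=\{\omega>\nu,\ x<-R\}$. It gives
$$\omega\le2\nu\quad\text{for }x\le-2\Lambda^2.\tag{9}$$

## 4. Vorticity is confined to a thin stream tube

**Proposition 6.** *We have $\omega\le6\nu$ on $\{\psi\ge\delta,\ x\le6\Lambda^2\}$.*

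*Proof.* Let $n=3600$ and $d=\delta/(2n+1)$. It suffices to prove the following.

**Claim.** *Let $d\le s_0\le\delta-2d$, $8\Lambda^2\le X\le(2n+6)\Lambda^2$ and $M\ge\nu$. If $\omega\le M$ on $\{\psi\ge s_0,\ x\le X\}$, then*
$$\omega\le4\nu+\nu^{1/400}M\quad\text{on }\{\psi\ge s_0+2d,\ x\le X-2\Lambda^2\}.$$

Indeed, start from $s_0=d$, $X=(2n+6)\Lambda^2$ and $M=\nu^{-8}$. After $n$ steps the bound is at most $5\nu+\nu^{9}\nu^{-8}=6\nu$.

To prove the Claim, put
$$b=3\nu+\nu^{1/400}M,\qquad W=\{s_0<\psi<s_0+d,\ -4\Lambda^2<x<X\}\subset D .$$
Let $\chi,\mu,Z$ be given by Lemma 4.

*Step 1: some component of $W\cap\{\omega<b\}$ meets both $\{x<-3\Lambda^2\}$ and $Z$.*

Suppose not. Let $V$ be the union of the components of $W\cap\{\omega<b\}$ that do not meet $\{x<-3\Lambda^2\}$. Define
$$f_1=(\omega-2\nu)_+\mathbf 1_W,\qquad f_2=(b-\omega)\mathbf 1_V .$$
Both functions lie between $0$ and $4M$. By our supposition,
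$$f_1+f_2\ge b-2\nu\ge\nu^{1/400}M\quad\text{on }W\cap Z.\tag{10}$$

Let $\varphi(s)=\sin(\pi(s-s_0)/d)$ on $[s_0,s_0+d]$ and $\varphi=0$ elsewhere. Put $\eta=\varphi(\psi)\chi$. By (9), $f_1\eta$ vanishes on $\partial W$. By the definition of $V$, $f_2\eta$ vanishes on $\partial V$. So (8) applies to both functions.

Since $u\cdot\nabla\psi=0$, (7) gives
$$\nu|\nabla\eta|^2+\eta\,u\cdot\nabla\eta\le2\nu\varphi'(\psi)^2|u|^2-\tfrac12\varphi(\psi)^2\mu+(\nu+\mathcal E)\mathbf 1_Z .$$
By (4), $\int_W\varphi'(\psi)^2|u|^2\le C\Lambda^2/d$. Hence
$$\int f_i^2\,\varphi(\psi)^2\mu\le CM^2\nu\Lambda^2/d\qquad(i=1,2).\tag{11}$$

On the other hand, $\varphi(\psi)^2u$ is divergence free, and its flux through a vertical section is $\int\varphi^2\,ds=d/2$. Therefore
$$\int\varphi(\psi)^2\mu\ge-\frac12\int\varphi(\psi)^2\,u\cdot\nabla\chi^2=\frac d4.\tag{12}$$

Together, (10)–(12) give $\nu^{1/200}\le C\nu\Lambda^2/d^2\le C\nu^{1/100}\Lambda^2$. This is false for small $\nu$.

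*Step 2: conclusion.*

By Step 1 there is a simple polygonal arc $\gamma\subset W\cap\{\omega<b\}$ that crosses the rectangle $(-3\Lambda^2,X-\Lambda^2)\times(0,1)$ from left to right. It divides the rectangle into an upper part $U_+$ and a lower part $U_-$. The half obstacle is connected, touches the axis, and misses $\gamma$. So $U_+\subset D$.

We have $\omega\le b$ on $\gamma$, on the top of $U_+$, and, by (9), on its left side. Lemma 5 gives $\omega\le b+\nu^2$ in $U_+\cap\{x\le X-2\Lambda^2\}$.

In $U_-$, the subharmonic function $\psi$ is at most $s_0+d$ on $\gamma$ and on the axis, and at most $1$ on the two sides. Comparison with a harmonic function gives
$$\psi\le s_0+d+2\cos y\,\big(e^{-(x+3\Lambda^2)}+e^{x-X+\Lambda^2}\big)\quad\text{in }\overline{U_-}.$$
The right side is less than $s_0+2d$ for $-2\Lambda^2\le x\le X-2\Lambda^2$. In this range of $x$, every point with $\psi\ge s_0+2d$ therefore lies in $U_+$. The range $x\le-2\Lambda^2$ is covered by (9). This proves the Claim. ∎

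## 5. Strong vorticity persists in the wake

The no-slip condition forces a definite amount of vorticity to be in motion.

**Lemma 7.**
$$\int_{\{\psi<\delta,\ |x|<\Lambda^2\}}\omega|u|^2\ge c\ell^2.$$

*Proof.* Regard $G=(u_1-iu_2)^2$ as a bounded Lipschitz function of $z=x+iy$ on the cylinder $\mathbb C/2i\mathbb Z$. It vanishes on $K$, and
$$\partial_{\bar z}G=i\omega\,(u_1-iu_2).$$
Let $G_0(x)$ be the mean of $G$ in $y$. Then $G_0'$ is twice the mean of $\partial_{\bar z}G$, and
$$G-G_0=\kappa*\partial_{\bar z}G,\qquad \kappa(z)=\tfrac12\big(\coth(\pi z/2)-\operatorname{sgn}x\big).$$
Indeed, the difference of the two sides is bounded and holomorphic, with zero mean in $y$. For $|y|\le1$ we have $|\kappa(z)|\le C(1+|z|^{-1})e^{-\pi|x|}$.

Put $\mathcal I=\int_S\omega|u|e^{-|x|}$. On $\{|x|<1\}$, both the $L^1$ norm of $G-G_0$ and the oscillation of $G_0$ are at most $C\mathcal I$.

The obstacle contains the disc $B(0,c\ell)$, on which $G=0$. The mean of any translate of $|z|^{-1}$ over this disc is at most $C/\ell$. So the mean of $|G_0|=|G-G_0|$ over the disc is at most $C\mathcal I/\ell$. Since $\int_0^1u_1\,dy=1$, we conclude that
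$$1\le\int_{|x|<1}|u|^2=\int_{|x|<1}|G|\le C\mathcal I/\ell .$$

By Lemma 1, the region $|x|\ge\Lambda^2$ contributes at most $C\nu^{-16}e^{-\Lambda^2}$ to $\mathcal I$. By Proposition 6 and (4), the region $\{\psi\ge\delta,\ |x|<\Lambda^2\}$ contributes at most $C\nu$. So the remaining region contributes at least $c\ell$. The lemma follows from Cauchy–Schwarz, since $\int_{|x|<\Lambda^2}\omega e^{-|x|}\le C$. ∎

**Proposition 8.** *There is a simple arc $\Gamma$ from the upper half of $\partial K$ to the line $x=5\Lambda^2$, lying in $D\cap\{x<5\Lambda^2\}$ except for its endpoints, such that*
$$\omega>a\ \text{ and }\ \psi<\delta\ \text{ on }\Gamma,\qquad \Gamma\cap B(A,\rho)=\emptyset .$$

*Proof.* Choose a smooth $F$ with $F(s)=s^2$ on $[0,\delta]$, $F=0$ on $[2\delta,\infty)$, and $|F^{(j)}|\le C\delta^{2-j}$ for $j=0,1,2$. Choose a cutoff $\theta(x)\ge0$ equal to one on $[-2\Lambda^2,5\Lambda^2]$ and supported within distance one of this interval.

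The function $F(\psi)\theta$ vanishes on $\partial D$ together with its gradient. Testing $\mathcal L\omega=0$ with it gives
$$\nu\int\theta\omega\big(F''|u|^2+F'\omega\big)=-\int\omega\big(Fu_1\theta'+2\nu F'\psi_x\theta'+\nu F\theta''\big).\tag{13}$$

On the left, $\{\psi<\delta\}$ contributes at least $c\nu\ell^2$ by Lemma 7. The set $\{\delta\le\psi\le2\delta\}$ contributes $O(\nu^2\Lambda^2)$, by Proposition 6 and (4).

Let $a_*$ be the maximum of $\omega$ over $\{x\in\operatorname{supp}\theta'\}$. By (4) and Cauchy–Schwarz,
$$\int_{\{x\in\operatorname{supp}\theta',\ \psi<2\delta\}}\omega|u|\le C(a_*\delta)^{1/2}.$$
So the right side of (13) is at most $C\delta^{5/2}a_*^{1/2}+C\nu\delta^2$. Hence
$$a_*\ge c\,\ell^4\nu^2\delta^{-5}\ge c\,\nu^{-0.471}>a .$$

In view of (9), there is a point of $D$ with $x\ge5\Lambda^2$ and $\omega>a$. The component of $D\cap\{\omega>a\}$ containing it is bounded. By the maximum principle, its closure contains a point of $\partial D$ where $\omega>a$. That point must lie on $\partial K$.

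Join the two points by a simple arc through the component, and stop at the first meeting with $x=5\Lambda^2$. This is $\Gamma$. Proposition 6 gives $\psi<\delta$ on $\Gamma$, and Lemma 1 shows that $\Gamma$ misses $B(A,\rho)$. ∎

## 6. Proof of the theorem

Let $U\subset D$ be the Jordan domain under $\Gamma$. Its boundary consists of $\Gamma$, a vertical segment on $x=5\Lambda^2$, the axis back to $A$, and the arc of the upper half of $\partial K$ from $A$ to the start of $\Gamma$. The set $D\cap B(A,\rho)$ is connected and misses $\Gamma$, so it lies in $U$.

**Step 1: a lower bound for the vorticity in $U$.**

The function $g=\psi-\omega/k$ satisfies $\mathcal Lg\le0$ and $g\le1$, by (2). On the axis and the wall, $g\le0$ because $\psi=0$. On $\Gamma$, $g<\delta-a/k=0$. Lemma 5 gives
$$\omega\ge k(\psi-\nu)\quad\text{in }U\cap\{x\le4\Lambda^2\}.\tag{14}$$

**Step 2: a disc in $U$ that touches $\Gamma$.**

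For a disc $B$, write $\alpha B$ for the concentric disc with $\alpha$ times the radius.

At $A$ the wall has a vertical tangent, and the fluid lies to its right. So the discs $B(A+(t,t),\,t/10)$, $0<t\le c\ell$, have their triples in $D$. Continue this family continuously, over the obstacle and out to $x=-\infty$, by discs of radius at least $c\ell$ whose triples lie in $D\cap\{x<C\}$. Such a family is obtained by choosing one for $K_0$ and dilating it by $\ell$.

The closed disc with $t=\rho/2$ lies in $B(A,\rho)$, and hence in $U$. Since $U$ is bounded, there is a first later disc $B$ whose closure meets $\partial U$. It can meet $\partial U$ only on $\Gamma$. If $r$ is its radius, then
$$B\subset U,\qquad 3B\subset D\cap\{x<C\},\qquad \partial B\cap\Gamma\ne\emptyset,\qquad r\ge\rho/20 .$$
In particular,
$$kr^2\ge c\,\nu^{-0.015}.\tag{15}$$
The arc $\Gamma$ starts on $\partial K$, outside $3B$. So it meets every circle $\partial(\alpha B)$ with $1\le\alpha\le2$.

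**Step 3: there is little vorticity in the middle of $B$.**

By (14), $\Delta(\psi-\nu)\ge k(\psi-\nu)$ in $B$, and $\psi\le1$. Take a square of half-side $r/4$ centred at any point of $\frac12B$, with centred coordinates $(x',y')$. It lies in $B$. The maximum principle for $\Delta-k$ gives
$$\psi-\nu\le\frac{\cosh(\sqrt k\,x')+\cosh(\sqrt k\,y')}{\cosh(\sqrt k\,r/4)}$$
in the square. Evaluating at the centre and using (15), we get $0\le\psi\le2\nu$ in $\frac12B$.

Test $\Delta\psi=\omega$ with a cutoff supported in $\frac12B$ and equal to one on $\frac14B$. This gives
$$\int_{\frac14B}\omega\le C\nu.\tag{16}$$

**Step 4: vorticity diffuses into $B$.**

On $3B$ define
$$w=\Big(\log\frac{k\nu}{\omega}\Big)_+\ \text{ in }U,\qquad w=0\ \text{ outside }U .$$
Since $\omega>a>k\nu$ on $\Gamma$, the function $w$ vanishes near $\Gamma$ and is locally Lipschitz. On the open set $\{w>0\}$ we have
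$$\nu|\nabla w|^2=\nu\Delta w-u\cdot\nabla w,\qquad 0\le\psi\le2\nu .$$
The equation follows from $\mathcal L\omega=0$. The two bounds on $\psi$ follow from (H) and (14).

Let $\xi\in C_c^\infty(3B)$ equal one on $2B$, with $\|\nabla\xi\|_2\le C$. Test the equation with $\xi^2\min(w/\epsilon,1)$ and let $\epsilon\to0$:
$$\nu\int\xi^2|\nabla w|^2\le-2\nu\int\xi\,\nabla\xi\cdot\nabla w-\int\xi^2\,u\cdot\nabla w .$$
In the last integral, move the derivative off $\psi$. Since $\nabla w=0$ almost everywhere outside $\{w>0\}$,
$$\Big|\int\xi^2\,u\cdot\nabla w\Big|=\Big|\int\psi\big((\xi^2)_xw_y-(\xi^2)_yw_x\big)\Big|\le4\nu\int|\xi||\nabla\xi||\nabla w| .$$
The factor $\nu$ cancels, and we obtain $\|\nabla w\|_{L^2(2B)}\le6\|\nabla\xi\|_2\le C$.

In polar coordinates,
$$\int_1^2\Big(\operatorname*{osc}_{\partial(\alpha B)}w\Big)^2\frac{d\alpha}\alpha\le2\pi\int_{2B}|\nabla w|^2\le C .$$
Each of these circles meets $\Gamma$, where $w=0$. So $w\le C$ on $\partial(\alpha B)$ for some $\alpha\in(1,2)$.

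It follows that $\omega\ge ck\nu$ on the whole boundary of $U\cap\alpha B$. By the minimum principle, $\omega\ge ck\nu$ in $U\cap\alpha B$, which contains $B$. Thus
$$\int_{\frac14B}\omega\ge c\,k\nu r^2.\tag{17}$$

Inequalities (16) and (17) give $kr^2\le C$. For small $\nu$ this contradicts (15). Hence (H) is false, and the theorem is proved. ∎
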